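# Cutting surface-embedded graphs in time $n^{o(g)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cohen-Addad, Colin de Verdière, Marx and de Mesmay proved, under the Exponential Time Hypothesis (ETH), that the known exponents for Shortest Cut Graph and Multiway Cut on surfaces are optimal up to a logarithmic factor. We show unconditionally that these exponents are not optimal. Shortest Cut Graph on a surface of genus $g$ can be solved in time $n^{O(g/\sqrt{\log g})}$, with no further factor depending on $g$. For Multicut with $t$ terminals, the exponent $\sqrt{g^2+gt+t}$ also drops by a factor of order $\sqrt{\log g}$. On the hardness side, we reduce the loss in the Multiway Cut reduction from $\log(g+t)$ to $\log(g+2)$, and obtain lower bounds from hypotheses that survive the recent refutation of ETH.

## 1. Introduction

Graphs are unweighted, and $n$ is the number of vertices plus edges. Surfaces are closed and orientable. Logarithms are binary, and implied constants in the theorems are absolute. Put
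$$\tau=\tau(g,t)=\sqrt{g^2+gt+t}.$$

In **Shortest Cut Graph**, we are given a graph cellularly embedded on a surface of genus $g$, and an integer $\lambda$. We ask whether some subgraph with at most $\lambda$ edges has an open disk as its complement in the surface.

In **Multicut**, we are given a graph with $t$ terminals, a set of terminal pairs, and $\lambda$. We ask whether deleting at most $\lambda$ edges can separate all the given pairs. **Multiway Cut** is the case where all pairs are given.

### Previous results

The best known algorithms run in time $n^{O(g)}$ for Shortest Cut Graph (Erickson and Har-Peled [EH]) and $(g+t)^{O(g+t)}n^{O(\tau)}$ for Multicut in genus $g$ (Colin de Verdière [CdV]).

Under ETH, Cohen-Addad, Colin de Verdière, Marx and de Mesmay [CCMM] proved lower bounds on the exponent of $n$. They are $\Omega(g/\log g)$ for Shortest Cut Graph and $\Omega(\tau/\log(g+t))$ for Multiway Cut with $t\ge4$. Focke, Hörsch, Li and Marx [FHLM] extended the latter to $t=3$ and to other demand patterns, with the same loss. The planar bound $\Omega(\sqrt t)$ is due to Marx [Mar].

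In October 2026, preprints of OpenAI [Ope] and Claude [Cla] refuted ETH. They solve 3-SAT with $L$ clauses in time $2^{O(L/\sqrt{\log L})}$. The lower bounds above thus lost their hypothesis. The following two hypotheses remain open.

- **SH** (Stearns and Hunt [SH]; see [MIT]): for no $\epsilon>0$ can 3-SAT be solved in time $2^{O(L^{1-\epsilon})}$.
- **H$_c$**, for $c\ge1/2$: 3-SAT cannot be solved in time $2^{o(L/\log^c L)}$. This is a variant of a hypothesis of Li, discussed in [MIT].

### New results

**Theorem 1.** For $g\ge1$, Shortest Cut Graph can be solved deterministically in time
$$n^{O\left(g/\sqrt{\log(g+2)}\right)}.$$

**Theorem 2.** Multicut with $t$ terminals, on a graph embedded on a surface of genus $g$, can be solved deterministically in time
$$2^{O((g+t)^2)}\;n^{O\left(\tau/\sqrt{\log(g+2)}\right)}.$$

To our knowledge, these are the first improvements in the order of either exponent. They show that the logarithmic loss in [CCMM] cannot be removed: if $\log$ is replaced there by $\log^c$ for any $c<1/2$, both conclusions become false.

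We also sharpen the reduction behind the Multiway Cut lower bound, replacing $\log(g+t)$ by $\log(g+2)$.

**Theorem 3.** Let $g\ge0$ and $t\ge4$, with $g+t$ larger than an absolute constant. A 3-CNF formula with $L\ge(g+t)^3$ clauses can be transformed, in time
$$2^{O(L\log(g+2)/\tau)},$$
into an equivalent Multiway Cut instance of genus at most $g$ with at most $t$ terminals. For large $g$, the same holds for Shortest Cut Graph, taking $t=4$ in the bounds.

**Corollary 4.** Let $g(x)\ge0$ and $t(x)\ge4$ be computable in time $\operatorname{poly}(x)$, with $g+t=\Theta(x)$. Suppose one algorithm solves, for every $x$, Multiway Cut with genus at most $g(x)$ and at most $t(x)$ terminals in time $2^{\operatorname{poly}(x)}n^{a(x)}$.

1. Under H$_c$, the exponent $a$ is not $o\bigl(\tau/(\log(g+2)\log^c x)\bigr)$.
2. Under SH, it is not $O(\tau^{1-\epsilon})$ for any $\epsilon>0$.

The same holds for Shortest Cut Graph, with $g=x$ in place of $\tau$.

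**Limitations.** We do not determine the exponents. For Shortest Cut Graph under H$_{1/2}$, a gap remains between $g/\log^{3/2}g$ and $g/\sqrt{\log g}$. Theorem 2 gains nothing for bounded genus, and its parameter factor is larger than that of [CdV]. Positive integer weights up to $W$ can be simulated by replacing $n$ with $O(nW)$, but weights written in binary are not covered.

**Credit for the main tool.** Section 2 gives an algorithm for evaluating sums of products. The discovery that a factor $\sqrt{\log}$ can be saved for sparse sums belongs to [Ope, Cla]. We know those preprints through statements quoted in later papers. These concern bounded-degree networks [A], or constraints involving at most $N^{9/10}$ of the $N$ variables [B]. We need ring-valued tables that may each involve a constant fraction of the variables, so we give a complete proof. That proof may overlap with [Ope, Cla], and we claim no priority for it. None of our proofs depends on those preprints.

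## 2. Evaluating a sum of products

**Proposition 5.** Let $k\ge2$, $B\ge1$ and $1\le r\le kB$. Let $R$ be a commutative ring in which $2^r=0$. Let $T_1,\dots,T_k$ be $R$-valued tables, each on at most $B$ Boolean variables, such that every variable occurs in some table. Then
$$Z=\sum_x\prod_{i=1}^kT_i(x)$$
can be computed deterministically with $2^{O(kB/\sqrt{\log k})}$ bit operations and operations in $R$.

We will express $Z$ as the residue of a rational function modulo a polynomial $P$. We then reconstruct that function from its residue modulo a power of another polynomial $\Pi$, where it is cheap to evaluate.

### 2.1 Pfaffians

Let $K$ be an alternating bilinear form on a free module over a commutative ring, with an ordered basis of *generators*. In the exterior algebra, let $\partial_\psi$ denote the left derivative with respect to a generator $\psi$, and let $\varepsilon$ extract the constant term. Define
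$$C_K=\prod_{\psi<\psi'}\bigl(1+K(\psi,\psi')\,\partial_{\psi'}\partial_\psi\bigr),\qquad E_K=\varepsilon\circ C_K.$$
The operators $\partial_{\psi'}\partial_\psi$ commute and square to zero, so
$$E_{K+K'}=E_K\circ C_{K'}. \tag{1}$$
Expanding the product gives Wick's formula: for vectors $v_1,\dots,v_{2\ell}$,
$$E_K(v_1\cdots v_{2\ell})=\operatorname{Pf}\bigl(K(v_i,v_j)\bigr). \tag{2}$$
Hence $E_K$ is preserved by linear substitutions that preserve the form. It is also multiplicative on even elements supported on disjoint, mutually orthogonal sets of generators.

### 2.2 An elimination lemma

Put $\gamma_{ij}(w)=(-1)^i\binom{i+j}{i}w^{-i-j-1}$. Then $\gamma_{ji}(-w)=-\gamma_{ij}(w)$, and, as formal series,
$$\frac1{w+\alpha-\beta}=\sum_{i,j\ge0}\gamma_{ij}(w)\alpha^i\beta^j,\qquad
\gamma_{ij}(w+\xi)=\sum_{l\ge0}\binom{i+l}{i}\xi^l\gamma_{i+l,j}(w). \tag{3}$$

Let $S$ be a commutative ring and let $\kappa_1,\dots,\kappa_c\in S$. Take $q$ *sites* $u$, with positions $y_u\in S$ whose pairwise differences are units with known inverses.

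At each site $u$ take generators $\psi_{u,s,j}$ for $s\in[c]$ and $j\ge0$. Such a generator has *weight* $j+1$. The weight of a monomial is the sum of its generators' weights, and the weight of an element is the maximum over its monomials. Define an alternating form by
$$K(\psi_{u,s,i},\psi_{v,s,j})=\kappa_s\gamma_{ij}(y_u-y_v)\qquad(u\ne v), \tag{4}$$
with value zero on all other pairs.

**Lemma 6.** For each site $u$, let $f_u$ be an even element involving only generators at $u$. If the weights of the $f_u$ sum to at most $H\ge1$, then $E_K(\prod_uf_u)$ can be computed with $q^{O(q)}2^{O(\sqrt{cH})}$ operations.

The proof is the operator product recursion for free fermions, written over a ring.

*Proof.* For every $\beta>0$, the number of monomials of weight at most $H$ at one site is at most
$$\exp(\beta H)\prod_{j\ge1}\bigl(1+\exp(-\beta j)\bigr)^c\le\exp(\beta H+c/\beta).$$
Taking $\beta=\sqrt{c/H}$ gives $\exp(2\sqrt{cH})$. We show how to eliminate one site without increasing the total weight.

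Fix a site $u$ and replace $y_u$ by an indeterminate $X$. The desired value becomes a polynomial $\Phi(X)$ in the fractions $(X-y_v)^{-1}$, $v\ne u$. Since the differences of the $y_v$ are units, partial fractions give
$$\Phi(X)=\varepsilon(f_u)\,E_K\Bigl(\prod_{v\ne u}f_v\Bigr)+\sum_{v\ne u}\sum_{l\ge1}\frac{[\xi^{-l}]\,\Phi(y_v+\xi)}{(X-y_v)^l}. \tag{5}$$
The first term is the value obtained by setting all those fractions to zero.

Fix $v\ne u$ and put $X=y_v+\xi$. Write the form as $K'+K''$, where $K''$ consists of the entries between sites $u$ and $v$. Let $J$ be the substitution
$$\psi_{u,s,i}\longmapsto\sum_{l\ge0}\binom{i+l}{i}\xi^l\psi_{v,s,i+l},$$
which fixes the generators at other sites. By (3), $K'$ is the pullback under $J$ of the form (4) on the remaining sites. In particular, both vanish between $u$ and $v$. The operator $C_{K''}$ acts only on $f_uf_v$. By (1) and (2), coefficientwise in $\xi$,
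$$\Phi(y_v+\xi)=E_K\Bigl(JC_{K''}(f_uf_v)\prod_{w\ne u,v}f_w\Bigr).$$

Write $JC_{K''}(f_uf_v)=\sum_l\xi^lg_l$, and let $H_u,H_v$ be the weights of $f_u,f_v$. Temporarily give $\xi$ weight $-1$. Then $J$ preserves weight. Each contraction in $C_{K''}$ removes generators of total weight $i+j+2$ and introduces $\xi^{-i-j-1}$, so it does not increase weight. Therefore $g_l$ has weight at most $H_u+H_v+l$. Consequently
$$f'_v=\sum_{l\ge1}(y_u-y_v)^{-l}g_{-l}$$
is an even element at site $v$ of weight at most $H_u+H_v$.

Setting $X=y_u$ in (5) yields
$$E_K\Bigl(\prod_wf_w\Bigr)=\varepsilon(f_u)\,E_K\Bigl(\prod_{w\ne u}f_w\Bigr)+\sum_{v\ne u}E_K\Bigl(f'_v\prod_{w\ne u,v}f_w\Bigr).$$
These are $q$ instances on $q-1$ sites, each of total weight at most $H$. We recurse until no site remains.

To compute $f'_v$, apply the at most $cH^2$ relevant factors of $C_{K''}$ in turn. Then expand $J$ on each monomial, one generator at a time. Discard monomials whose generators have total weight above $H$, since they cannot contribute to a negative power of $\xi$. All retained powers of $\xi$ lie in $[-H,H]$. By the monomial count, this takes $2^{O(\sqrt{cH})}$ operations. ∎

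### 2.3 Proof of Proposition 5

For bounded $k$, use exhaustive summation. Otherwise choose $q=2^d$ with $d\ge3$ and $k^{1/3}/2<q\le k^{1/3}$.

**Step 1: a uniform network.** Distribute the tables evenly among $q$ sites, and multiply the tables at each site. Sum out the variables seen by only one site. For every other variable, join the sites that see it by a path of Boolean *wires*. The site tables enforce equality between wires representing the same variable. Each site now has at most $\Delta=4kB/q$ wires.

For each pair of sites, reroute the wires between them through intermediate sites, chosen cyclically among all $q$ sites, as in Valiant's two-phase routing [Val]. The intermediate site enforces equality of the two segments. If it is an endpoint, the wire stays direct. Any two sites are then joined by at most
$$2(\Delta/q+q)\le10kB/q^2$$
wires. Add dummy wires forced to zero until every pair has exactly $b=\lceil10kB/q^2\rceil$ wires.

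Now $Z$ is the sum, over wire assignments, of the product of the site tables $T_u$. Put
$$c=2b(q-1),\qquad N=cq.$$
Then $N=\Theta(kB)$ and $r\le N$. Each site table is constructed with $2^{O(N/q)}$ operations.

**Step 2: a Pfaffian expression.** Choose irreducible polynomials $\bar P,\bar\Pi\in\mathbb F_2[z]$ of degrees $d-1$ and $d$. Identify the sites with $\mathbb F_q=\mathbb F_2[z]/(\bar\Pi)$.

Let $\bar D$ be the least common multiple of all nonzero polynomials of degree less than $d$, other than $\bar P$. It is coprime to $\bar P$ and $\bar\Pi$. An irreducible polynomial of degree $i$ occurs in $\bar D$ at most $\lfloor(d-1)/i\rfloor$ times. Thus $\bar D$ divides $\prod_{j=1}^{d-1}(z^{2^j}-z)$, and
$$\deg\bar D<q. \tag{6}$$
Fix monic integer lifts of the irreducible polynomials of degree at most $d$, and extend the lifting multiplicatively. This defines $P,\Pi,D\in\mathbb Z[z]$.

For $a\in\mathbb F_q^*$ and $u\in\mathbb F_q$, let $\bar x_{a,u}$ be the polynomial of degree less than $d$ that represents $\bar Pu/a\in\mathbb F_q$. For $u\ne v$, the difference $\bar x_{a,u}-\bar x_{a,v}$ is nonzero. It equals $\bar P$ exactly when $v=u+a$. We can therefore choose integer lifts $x_{a,u}$ of degree less than $d$ such that
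$$x_{a,u}-x_{a,u+a}=\pm P.$$
Every other difference $x_{a,u}-x_{a,v}$ with $u\ne v$ has the form $p_0-2p_1$, where $p_0\mid D$ and $\deg p_1<d$. It is a unit in $R[z,1/D]$, because $2$ is nilpotent.

Take generators $\theta_{u,s}$, where $s=(a,i,\nu)$ ranges over the $c$ elements of $\mathbb F_q^*\times[b]\times\{1,2\}$. Define an alternating form over $R[z,1/D]$ by
$$M(\theta_{u,s},\theta_{v,s})=\frac{P}{x_{a,u}-x_{a,v}}\qquad(u\ne v),$$
with value zero on all other pairs. When $v=u+a$, the fraction is read as $\pm1$.

Let $w$ be the $i$th wire between $u$ and $v=u+a$, and fix an order of its two ends. Put
$$\mu_{u,w}=\theta_{u,(a,i,1)}\theta_{u,(a,i,2)},\qquad
\mu_{v,w}=\theta_{v,(a,i,2)}\theta_{v,(a,i,1)}.$$
With $\sigma$ ranging over assignments to the wires at $u$, define
$$f_u=\sum_\sigma T_u(\sigma)\prod_{w:\sigma_w=1}\mu_{u,w},\qquad
F=E_M\Bigl(\prod_uf_u\Bigr).$$

Modulo $P$, only the entries with $v=u+a$ survive, so $E_M$ factors over the wires. By (2), a wire contributes $1$ if both or neither of its two elements $\mu$ are present, and $0$ otherwise. Hence
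$$F\equiv Z\pmod P. \tag{7}$$

**Step 3: a degree bound.** Expand $1/(p_0-2p_1)$ as a geometric series. By (6), every entry of $M$ has the form
$$\sum_{j<r}\frac{2^jG_j}{D^{j+1}},\qquad G_j\in\mathbb Z[z],\quad\deg G_j\le2q(j+1).$$
A product of $\ell$ entries therefore has the form $\sum_{j<r}2^jG'_j/D^{j+\ell}$, with $\deg G'_j\le2q(j+\ell)$.

There are $N$ generators, so $F$ is an $R$-linear combination of such products with $\ell\le N$. Since $r\le N$, the element $D^{2N}F$ is a polynomial in $R[z]$ of degree at most $4qN$.

Put $e=\lfloor4qN/d\rfloor+1$. The monic polynomial $\Pi^e$ has degree greater than $4qN$. So $F\bmod\Pi^e$ determines $D^{2N}F$: multiply by $D^{2N}$ and take the remainder. Reducing this polynomial modulo $P$ and multiplying by the inverse of $D^{2N}$ gives $Z$, by (7).

**Step 4: evaluation modulo $\Pi^e$.** The ring $A=(\mathbb Z/2^r)[z]/(\Pi^e)$ is local. Its maximal ideal $\mathfrak m=(2,\Pi)$ satisfies $\mathfrak m^{e+r}=0$, and its residue field is $\mathbb F_q$. Arithmetic in $A$, including inversion of units, takes time polynomial in $N$. We work over $S=A\otimes R$.

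Choose lifts $y_u\in A$ of $u$, and lifts $\zeta_a\in A$ of $\bar P/a$. The $\zeta_a$ are units, and
$$x_{a,u}=\zeta_a(y_u+\delta_{a,u})\qquad\text{with }\delta_{a,u}\in\mathfrak m.$$
The positions $y_u$ do not depend on $a$, which allows us to apply Lemma 6.

For $s=(a,i,\nu)$, put $\kappa_s=P/\zeta_a$. By (3), the substitution
$$\theta_{u,s}\longmapsto\sum_{j<e+r}\delta_{a,u}^{\,j}\,\psi_{u,s,j}$$
pulls the form (4) back to $M$.

Split the image of $f_u$ as $\sum_jf_{u,j}$, where $f_{u,j}$ collects the monomials whose third indices sum to $j$. This element has weight at most $c+j$, and its coefficients lie in $\mathfrak m^jS$. Thus, in $S$,
$$F=\sum_{(j_u):\ \sum_uj_u<e+r}E_K\Bigl(\prod_uf_{u,j_u}\Bigr).$$

There are at most $(e+r)^q$ terms. Each has total weight at most
$$H=N+e+r=O(qN/d),$$
so $cH=O(N^2/d)$. The required $f_{u,j}$ are computed by truncated expansion, as in Lemma 6. That lemma bounds the total work by
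$$(qN)^{O(q)}\,2^{O(N/\sqrt d)}.$$
Since $q\le N^{1/3}$ and $d=\Theta(\log k)$, this is $2^{O(kB/\sqrt{\log k})}$. ∎

## 3. Shortest Cut Graph

Enumerating the $g^{\Theta(g)}$ possible shapes of a cut graph would be too expensive when $n$ is polynomial in $g$. We instead sum over the shapes, and test the topology with a determinant.

Let $G$ be embedded on $\mathscr S$. We have $g\le n$, and we may assume $0\le\lambda\le n$. Homology in this section has rational coefficients.

**Lemma 7.** A connected subgraph $C\subseteq G$ contains a cut graph if and only if $H_1(C)\to H_1(\mathscr S)$ is onto.

*Proof.* A cut graph is the 1-skeleton of a cell decomposition of $\mathscr S$, which gives one direction.

Conversely, let $C'$ consist of a spanning tree of $C$ and $2g$ edges of $C$ whose fundamental cycles form a homology basis. Then $H_1(C')\to H_1(\mathscr S)$ is an isomorphism. If $C'$ had more than one face, the oriented boundary of a face would be a nonzero element of the kernel. So $C'$ has one face. Its Euler characteristic is $(2-2g)-(1-2g)=1$, so it is a disk. ∎

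### 3.1 Layouts

A tree–cotree decomposition [Epp] gives, in polynomial time, $2g$ simple dual cycles that form a homology basis. For a walk $w$ in $G$, let $h(w)\in\mathbb Z^{2g}$ record its signed crossing numbers with them. The map $h$ is linear on 1-chains, and on cycles it identifies $H_1(\mathscr S)$ with $\mathbb Q^{2g}$.

Put $p=4g-2$ and $m=6g-3$. A *layout* consists of:

- a cubic multigraph $\Gamma$ on $[p]$, with oriented edges labelled by $[m]$;
- a map $\phi:[p]\to V(G)$;
- for each edge $e$ from $i$ to $j$, a walk $w_e$ from $\phi(i)$ to $\phi(j)$, possibly of length zero.

Its *length* is $\sum_e|w_e|$. Its matrix has one row for each edge, namely
$$\rho(i,j,w_e)=\bigl(\mathbf 1_j-\mathbf 1_i,\ h(w_e)\bigr)\in\mathbb Z^{p-1}\times\mathbb Z^{2g}.$$
Here $\mathbf 1_i$ is the $i$th unit vector, and $\mathbf 1_p=0$. The matrix is square because $m=p-1+2g$. A layout is *good* if its determinant is nonzero.

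**Lemma 8.** There is a cut graph with at most $\lambda$ edges if and only if there is a good layout of length at most $\lambda$.

*Proof.* The left kernel of the matrix consists of the cycles of $\Gamma$ with null-homologous image. If $\Gamma$ has $\ell$ components, its cycle space has dimension $2g-1+\ell$. A layout is therefore good exactly when $\Gamma$ is connected and $H_1(\Gamma)\to H_1(\mathscr S)$ is an isomorphism. By Lemma 7, the image of a good layout contains a cut graph.

Conversely, take a cut graph. Repeatedly remove vertices of degree one, and then suppress vertices of degree two. Split each vertex of degree above three into a tree whose edges are mapped to walks of length zero. The result is a connected cubic multigraph of cycle rank $2g$. It has $p$ vertices and $m$ edges, and gives a good layout of no greater length. ∎

We next restrict the walks, using an algebraic form of the shortest-path property in [EH]. Fix a shortest path $\pi(u,v)$ for every ordered pair of vertices. A walk from $u$ to $v$ is *canonical* if it has one of the forms
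$$\pi(u,x)\,\pi(x,v)\qquad\text{or}\qquad\pi(u,x)\,a\,\pi(y,v),$$
where $a$ is an edge traversed from $x$ to $y$. There are $O(n)$ canonical walks for each pair $u,v$. Walks of length zero are canonical.

**Lemma 9.** In Lemma 8, all walks may be required to be canonical.

*Proof.* Let $w=x_0a_1x_1\cdots a_\ell x_\ell$ be a walk from $u$ to $v$ in a good layout, with $\ell\ge1$. Put
$$A_i=\pi(u,x_i)\,\pi(x_i,v),\qquad B_i=\pi(u,x_{i-1})\,a_i\,\pi(x_i,v).$$
These walks have length at most $\ell$. As 1-chains,
$$w=\sum_{i=1}^{\ell}B_i-\sum_{i=1}^{\ell-1}A_i.$$
The coefficients sum to one, so the same identity holds for the corresponding matrix rows. The determinant is linear in each row. Hence replacing $w$ by some $A_i$ or $B_i$ keeps it nonzero. Do this for each edge of $\Gamma$. ∎

Let $\Sigma$ be the sum of the squared determinants of all layouts with canonical walks and length at most $\lambda$. The instance is positive exactly when $\Sigma>0$.

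There are $n^{O(g)}$ such layouts, and their matrix entries are $O(n)$ in absolute value. Thus $0\le\Sigma<2^r$ for some $r=O(g\log n)$. It suffices to compute $\Sigma$ modulo $2^r$.

### 3.2 Proof of Theorem 1

We encode squared determinants in an exterior algebra, following an idea used in [BCKN, BDH]. Let $R$ be the even part of the exterior algebra on $\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_m$ over
$$(\mathbb Z/2^r)[X]/(X^{\lambda+1}).$$
This ring is commutative, and its operations take time $2^{O(g)}n^{O(1)}$. For any rows $\rho_1,\dots,\rho_m$,
$$\prod_{e=1}^m(\rho_e\cdot\alpha)(\rho_e\cdot\beta)=\det(\rho_1,\dots,\rho_m)^2\prod_{l=1}^m\alpha_l\beta_l.$$
Define
$$\Omega(i,j,u,v)=\sum_wX^{|w|}\bigl(\rho(i,j,w)\cdot\alpha\bigr)\bigl(\rho(i,j,w)\cdot\beta\bigr),$$
where $w$ ranges over the canonical walks from $u$ to $v$. Consider
$$\sum_{\Gamma,\phi}\ \prod_{e=(i,j)\in E(\Gamma)}\Omega\bigl(i,j,\phi(i),\phi(j)\bigr). \tag{8}$$
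The coefficient of $\prod_l\alpha_l\beta_l$ in (8) is a polynomial in $X$ whose coefficients sum to $\Sigma$ modulo $2^r$.

To evaluate (8), put $Q=\lceil g^{1/3}\rceil$. Partition $[p]$ into balanced groups $V_1,\dots,V_Q$, and partition $[m]$ into balanced groups $E_1,\dots,E_Q$. Describe a pair $(\Gamma,\phi)$ by the sets
$$Y_{ab}=\bigl\{(\eta,i,\phi(i)):\ \eta\text{ is an end of an edge in }E_b,\text{ attached to }i\in V_a\bigr\}.$$

Enumerate the matrices of sizes $n_{ab}=|Y_{ab}|$. Their row sums are $3|V_a|$ and their column sums are $2|E_b|$. There are at most $(2m+1)^{Q^2}=2^{O(g)}$ such matrices.

For a fixed matrix, encode each $Y_{ab}$ as a sorted list using $O(n_{ab}\log n)$ Boolean variables. Define the following $2Q$ tables, all equal to zero on invalid encodings.

- The table of $V_a$ reads $Y_{a1},\dots,Y_{aQ}$. It equals $1$ if each $i\in V_a$ occurs in exactly three triples, all with the same third entry. Otherwise it equals $0$.
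- The table of $E_b$ reads $Y_{1b},\dots,Y_{Qb}$. It equals $0$ unless each end of each edge in $E_b$ occurs exactly once. In that case it equals the product of the corresponding values of $\Omega$.

The assignments that pass all checks correspond bijectively to the pairs $(\Gamma,\phi)$ with the chosen size matrix. Summing the resulting values over all size matrices therefore gives (8).

Each table has at most $B=O((g/Q)\log n)$ variables. Enlarge $B$ by a constant factor, if necessary, so that $r\le2QB$. Proposition 5 gives total time
$$2^{O(g)}\,n^{O(1)}\,2^{O\left(g\log n/\sqrt{\log(2Q)}\right)}.$$
Since $\log(2Q)=\Theta(\log(g+2))$ and $g\le n$, this is $n^{O(g/\sqrt{\log(g+2)})}$. ∎

## 4. Multicut

We follow the dual approach of [CdV], and record topology by $\mathbb F_2$-homology signatures as in [EN].

Components can be treated separately. So assume that $G$ is connected and cellularly embedded in genus at most $g$, and that at least one pair must be separated. Assume also $0\le\lambda\le n$. Identify the edges of $G$ with those of its dual $G^*$.

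### 4.1 Patterns

Choose $2g$ cycles of $G$, some possibly empty, which together with the facial boundaries span its cycle space over $\mathbb F_2$. Also choose a path from a fixed vertex to each terminal. The *signature* of an edge set, or of a dual walk, records its intersection parities with these cycles and paths. Edges of a walk are counted with multiplicity.

An edge set is an even subgraph of $G^*$ exactly when it is orthogonal to all facial boundaries of $G$. The cuts of $G$ form the orthogonal complement of its cycle space. This gives the following criterion.

**($\ast$)** An even subgraph of $G^*$ is a cut of $G$ exactly when its $2g$ cycle coordinates vanish. That cut has terminals $a$ and $b$ on opposite sides exactly when its path coordinates at $a$ and $b$ differ.

Put $m=3(2g+t)$. A *pattern* is a multigraph $\Gamma$ of genus at most $g$ and maximum degree at most three, with at most $m$ vertices and at most $m$ edges. Each edge is labelled by a signature.

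A pattern is *valid* if, for each required pair $a,b$, some even subgraph of $\Gamma$ has a label sum whose cycle coordinates vanish and whose coordinates at $a$ and $b$ differ.

A *realization* maps the vertices of $\Gamma$ to vertices of $G^*$. It maps each edge to a walk between the images of its ends, with the prescribed signature. Its length is the total length of these walks.

**Lemma 10.** The minimum size of a multicut equals the minimum length of a realization of a valid pattern.

*Proof.* Take a realization of a valid pattern and a required pair $a,b$. Add, modulo two, the walks of the even subgraph that witnesses validity for this pair. The result is an even subgraph of $G^*$. By ($\ast$), it is a cut separating $a$ from $b$. Hence the edges used by the realization form a multicut.

Conversely, let $M$ be a minimum multicut. Each edge of $M$ joins two different components of $G-M$ that both contain terminals, since otherwise it could be restored. As $G$ is connected, $G-M$ has at most $t$ components. Also, every edge of $M$ lies in a cut contained in $M$. So the dual subgraph $M^*$ has no vertex of degree one.

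Consider the linear map from the cycle space of $M^*$ to the $2g$ cycle coordinates. By ($\ast$), its kernel consists of the cuts contained in $M$, and these form a space of dimension at most $t-1$. Thus $M^*$ has cycle rank at most $2g+t-1$.

Suppress the vertices of degree two, leaving a single loop for each component that is a cycle. Split vertices of degree above three into trees drawn on the surface, and map the new edges to walks of length zero. These operations preserve the cycle space. A resulting component of cycle rank $\rho$ has at most $3\rho$ edges, and no more vertices than edges.

Label each edge by the signature of its walk. This gives a pattern with a realization of length $|M|$. It is valid: for a required pair $a,b$, use the cut around the component of $a$ in $G-M$. ∎

### 4.2 Grouping a pattern into few tables

Put $w=\sqrt{m/(g+1)}\ge1$. Note that $(g+1)w=O(\tau)$.

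**Lemma 11.** The vertices of a pattern can be ordered and divided into $O(g+1)$ intervals with the following properties. Only $O(w)$ edges leave each interval. Inside each interval, only $O(w)$ internal edges cross any gap of the order.

*Proof.* We use two standard facts about graphs with at most $m$ vertices.

- A graph of bounded degree and genus at most $g$ can be made planar by deleting $O(\sqrt{gm})$ edges [DV].
- In a planar graph, deleting $O(\sqrt{m/\epsilon})$ vertices leaves components with at most $\epsilon m$ vertices each [LT].

Apply them in turn with $\epsilon=1/(g+1)$, deleting the edges incident with the selected vertices. We obtain a set $Y$ of $O((g+1)w)$ edges such that each component of $\Gamma-Y$ is planar and has at most $w^2$ vertices.

Order each component by recursively applying the planar separator theorem. The separator sizes decrease geometrically and the degree is bounded, so each gap is crossed by $O(w)$ edges. Concatenate these orders.

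Now cut the order greedily into intervals containing at most $w+3$ ends of edges of $Y$, with at least $w$ such ends in every interval but the last. There are $O(1+|Y|/w)=O(g+1)$ intervals. Restoring $Y$ adds only $O(w)$ edges incident with each interval, which gives both properties. ∎

### 4.3 Proof of Theorem 2

Enumerate all patterns, using rotation systems to certify their genus, and retain the valid ones. For each, find the structure of Lemma 11 by exhaustive search. This takes time $2^{O((g+t)^2)}$.

For every pair of dual vertices and every signature, compute the length of a shortest walk with these ends and this signature. Breadth-first search on pairs consisting of a vertex and a signature does this in time $2^{O(g+t)}n^{O(1)}$. For a fixed pattern, each edge now has a cost determined by the images of its ends.

Let $W$ be the set of vertices incident with edges between different intervals. Assign each edge to the interval containing its later end. For an interval $I$, let $W_I$ consist of the vertices of $W$ that lie in $I$ or are adjacent to $I$. Then $|W_I|=O(w)$.

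Given images for $W_I$, let $\mu_I$ be the minimum total cost of the edges assigned to $I$, over all images of $I\setminus W$. By Lemma 11, dynamic programming along $I$ computes all these values in time $2^{O(g+t)}n^{O(w)}$.

Give $I$ the table $X^{\mu_I}$ with values in $(\mathbb Z/2^r)[X]/(X^{\lambda+1})$, where $X^\infty=0$. Encode the images in binary, and let the table vanish on invalid encodings. After adding constant tables, we have $k=\Theta(g+2)$ tables, each on at most $B=O(w\log n)$ bits.

Choose $B$ strictly larger than the number of bits in any table, and put $r=kB$. There are then fewer than $2^r$ assignments. So the sum of products is nonzero exactly when the pattern has a realization of length at most $\lambda$.

Proposition 5 evaluates this sum in time
$$n^{O\left((g+1)w/\sqrt{\log(g+2)}\right)}=n^{O\left(\tau/\sqrt{\log(g+2)}\right)}.$$
This bound also absorbs $n^{O(w)}$. Lemma 10 completes the proof. ∎

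## 5. Lower bounds

We use the gadget reductions of [CCMM, Sections 3–6], which do not depend on ETH. Take a binary constraint satisfaction problem (CSP) with domain size $\Delta$ and a connected primal graph on $k$ vertices. In time $\operatorname{poly}(k\Delta)$, those reductions construct the following equivalent instances.

**(a)** If the primal graph is 4-regular and bipartite: a Shortest Cut Graph instance of genus $O(k)$, and a Multiway Cut instance of genus $O(k)$ with four terminals.

**(b)** If the primal graph is 4-regular and cellularly embedded in genus at most $g$: a Multiway Cut instance of genus at most $g$ with at most $12k$ terminals.

Up to constant factors, both statements apply to any connected primal graph with $O(k)$ edges, embedded in genus at most $g$ for (b). Indeed, a CSP transfers to any graph containing its primal graph as a minor, by using equality constraints and trivial constraints. First split vertices and subdivide edges to make the graph simple and of maximum degree at most three. Then proceed as follows.

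- For (a), subdivide every edge. Until the graph is 4-regular, take two copies and join corresponding vertices of degree below four. This takes at most three rounds and preserves bipartiteness.
- For (b), draw a path of length two alongside every edge. Replace each vertex of degree six by a triangle, with two consecutive edges at each corner. Join each vertex of degree two to the two degree-three vertices of a new octahedron minus an edge. The result is 4-regular and lies on the same surface.

### Proof of Theorem 3

We first build a CSP from parameters $Q,\delta\ge1$, where $Q$ is a power of two, $Q^3\le L$ and $Q\delta\le L$.

**Routing.** Let $H$ be the binary de Bruijn graph on $Q$ vertices, viewed as a connected 4-regular multigraph. Distribute the clauses evenly among its vertices. For each variable, join the clauses containing it by a path of Boolean wires. Each clause has at most six wire ends.

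Route the wires through intermediate vertices as in Step 1 of Section 2.3. Any two distinct vertices are then joined by $O(L/Q^2+Q)=O(L/Q^2)$ segments.

Send a segment from $u$ to $v$ along the walk of length $\log Q$ that shifts in the bits of $v$. At each step, exactly $Q$ of the $Q^2$ ordered pairs $(u,v)$ occupy any given vertex. Hence each vertex receives at most
$$\Lambda=O\bigl(L\log(2Q)/Q\bigr)$$
wire visits.

**Grids.** Fix a rotation system for $H$. As in [CCMM], replace each vertex by a $\delta\times\delta$ grid, with one side for each incident edge end. Replace each edge by $\delta$ noncrossing edges between the corresponding sides. The resulting graph lies on the same surface and has $O(Q\delta^2)$ edges.

Spread the wires on each edge of $H$ evenly over its $\delta$ copies. Spread the clauses in each grid evenly along its diagonal.

Inside a grid, extend each arriving or departing wire perpendicularly from its side to the diagonal. To connect diagonal positions $(i,i)$ and $(j,j)$, use row $i$ and column $j$. Each index is associated with $O(\Lambda/\delta+1)$ ends. Therefore each grid vertex carries
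$$O(\Lambda/\delta+1)=O\left(\frac{L\log(2Q)}{Q\delta}\right)$$
wires.

**The CSP.** A value at a grid vertex assigns a bit to every wire through it. Constraints on edges enforce agreement along wires. A vertex holding a clause also checks that its wires for the same variable agree and that they allow the clause to be satisfied. This unary condition can be included in an incident binary constraint.

The CSP is equivalent to the formula, and its domain size is
$$2^{O(L\log(2Q)/(Q\delta))}.$$

**Parameters.** Let $C_0$ be a sufficiently large absolute constant.

If $t\le C_0(g+1)$, then $g$ is large and $\tau=\Theta(g)$. Take $\delta=1$, and take $Q=\Theta(g)$ small enough that (a) produces genus at most $g$. This case also proves the statement for Shortest Cut Graph.

Otherwise, let $Q$ be the largest power of two not exceeding $\max(1,g)$, and put
$$\delta=\bigl\lfloor\sqrt{t/(C_0Q)}\bigr\rfloor\ge1.$$
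For $Q=1$, embed $H$ in the sphere. For $Q\ge2$, Euler's formula shows that any rotation system has genus at most $(Q+1)/2\le g$. Applying (b) produces $O(Q\delta^2)$ terminals, which is at most $t$ by the choice of $C_0$.

In both cases $Q\delta=\Theta(\tau)$ and $\log(2Q)=O(\log(g+2))$. Since $L\ge(g+t)^3$, the conditions on $Q$ and $\delta$ hold, and factors polynomial in $L$ are absorbed in the claimed time bound. ∎

### Proof of Corollary 4

Given a formula with $L$ clauses, take $x=\lfloor L^\eta\rfloor$. Choose the constant $\eta>0$ small enough that, for large $L$, we have $(g+t)^3\le L$ and the factor $2^{\operatorname{poly}(x)}$ is at most $2^{\sqrt L}$.

We may assume $a(x)\ge1$. Theorem 3 and the assumed algorithm then decide the formula in time
$$2^{O\left(\sqrt L+a(x)\,L\log(g+2)/\tau\right)}.$$

If $a=o\bigl(\tau/(\log(g+2)\log^cx)\bigr)$, this is $2^{o(L/\log^cL)}$, contradicting H$_c$.

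If $a=O(\tau^{1-\epsilon})$, use $\tau=\Omega(\sqrt x)$. The time is then $2^{O(L^{1-\epsilon'})}$ for some $\epsilon'>0$, contradicting SH. ∎
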